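# Tight Bounds for Distributed Paging

Claude

*Autonomous unpublished manuscript*

**Abstract.** In distributed paging, $n$ processors in a metric space have caches of total size $m$, and they serve online reads and writes to shared files. Files may be copied, moved and discarded, but each must remain in at least one cache. We show that the randomized competitive ratio of this problem is $\Theta(\log n\log m)$. The upper bound holds on every network and uses no extra memory, whereas the polylogarithmic algorithm of Awerbuch, Bartal and Fiat (SODA 1996) needs enlarged caches. The lower bound holds on a line. It improves the $\Omega(\log^2 n)$ bound of Bubeck, Coester and Rabani (STOC 2023).

The algorithm uses a relaxation that resembles the hitting set relaxation for $k$-server of Gupta, Kumar and Panigrahi (FOCS 2021), which is truncated at every node of a tree. We show that limited memory makes our truncated constraints valid, and that together they describe distributed paging on the tree up to a constant factor. We then satisfy all of them at once, losing a single logarithm.

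## 1 Introduction

Distributed paging, also called constrained file allocation, was introduced by Bartal, Fiat and Rabani [BFR95] to model shared data in a network with limited memory. A read is served by the nearest copy of a file, and a write must reach every copy. The algorithm pays for this communication and for copying files. It may discard any copy of a file except the last. The problem contains paging, online Steiner tree, and $k$-server on $k+1$ points.

On uniform networks the randomized competitive ratio is $\Theta(\log m)$ [ABF93]. On general networks, Awerbuch, Bartal and Fiat [ABF98] obtained a ratio polylogarithmic in the size and diameter of the network, by giving the online algorithm polylogarithmically more memory than the optimum. To our knowledge, no polylogarithmic bound with equal memory has been published. The best lower bounds are $\Omega(\log m)$ from paging and $\Omega(\log^2 n)$ from $k$-server; Bubeck, Coester and Rabani [BCR23], who proved the latter, point out that no known upper bound matches it.

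What is the competitive ratio on general networks when the memory limits are exact? We answer this up to a constant factor, for all $n$ and $m$.

**Theorem 1.1 (Randomized Algorithm).** *On every network with $n\ge2$ processors and total capacity $m$, and for every file size $D\ge1$, distributed paging has an $O(\log n\log m)$-competitive randomized algorithm.*

**Theorem 1.2 (Lower Bound).** *For all $2\le n\le m$ and $D\ge1$, there is a line with at most $n$ equally spaced processors and total capacity at most $m$ on which every randomized algorithm has competitive ratio $\Omega(\log n\log m)$. This holds even if all requests are reads.*

In terms of memory alone, the ratio is therefore $\Theta(\log^2m)$. Theorem 1.1 follows from the embedding of [FRT04] and the next result on hierarchically well-separated trees (HSTs).

**Theorem 1.3 (Algorithm for HSTs).** *On HSTs of any depth, and hence on all ultrametrics, distributed paging has an $O(\log m)$-competitive randomized algorithm.*

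Our algorithm is centralized. We obtain it through the minimax theorem, and we make no claim about its running time.

### 1.1 Our Techniques

Gupta, Kumar and Panigrahi [GKP21] relax $k$-server on an HST to a covering problem whose variables record mass leaving subtrees. They truncate its constraints at each node and compose the local problems level by level. Their truncated constraints are an accounting device, and the optimum need not satisfy them. In distributed paging each subtree has a fixed amount of memory, so the optimum does satisfy a similar truncated constraint at every node. Our algorithm has three steps.

1. We represent duplicate copies by *tokens* attached to the internal nodes. The memory not used for distinct files plays the role of the servers, and it serves the tokens. The truncated constraint at a node says that this memory and the distinct files must fit in the subtree together. A solution to these constraints is not a placement of files, but it can be turned into one online at constant loss.

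2. Solving each truncated problem separately would lose a factor of the depth. Instead we assume that the input distribution is known, and we keep every quantity at or below the posterior *median* of its value in the optimum. Each truncated constraint has two terms, and two events of probability more than $1/2$ intersect. So all the constraints hold exactly.

3. We reduce writes and the file size to the read-only case, again at constant loss.

Step 2 loses fewer logarithms than the primal-dual solver of [GKP21]. It follows the plan of the tree allocation theorem in a recent OpenAI preprint on $k$-server [Ope26]. That plan uses convex functions of posterior rank probabilities, lazy estimates, slack that depends on subtree sizes, and a separate rule for the largest child. Their theorem bounds each allocation by a constant multiple of the posterior mean, which is too weak for exact capacities. We prove the median version from scratch.

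For the lower bound, the optimum copies one file along the whole line in each phase. To make room, it thins out one random file at each of $\log n$ distance scales. At every scale, the online algorithm pays $\Omega(\log m)$ times the length of the line to learn which file was thinned out.

### 1.2 Roadmap

We give the relaxation in §2 and convert its solutions into placements in §3. The algorithm for the relaxation is in §4, and its analysis is in §5. In §6 we add writes and the file size, and prove Theorems 1.1 and 1.3. Theorem 1.2 is proved in §7, which uses only the problem definition. Open problems appear in §8.

### 1.3 Related Work

Without memory limits, the problem is file allocation, whose ratio is $\Theta(\log n)$ [BFR95, ABF03]. Without replication, it is constrained file migration, for which Bartal [Bar96] gave an $O(\log m)$-competitive algorithm on HSTs. Li, Plaxton, Tiwari and Venkataramani [LPTV06] studied read-only caching on ultrametrics. They obtained a constant ratio with caches enlarged by a factor linear in the depth.

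Polylogarithmic algorithms for $k$-server appear in [BBMN15, BCLLM18, GKP21], and [Ope26] announces the ratio $O(\log^2k)$ on all metrics. Designing online algorithms from the posterior of the optimum is developed as a general method in [KMPS26]. Our rounding is a form of the balanced rounding of [BBMN15]; see also [CC26, Ope26]. Handling the file size by coin flips is standard [BFR95, BCI01]. Our lower bound uses the coupon-collector argument for paging [FKL+91] at each scale.

## 2 A Covering Relaxation

**The problem.** The processors form a metric space $(X,d)$. Processor $x$ has capacity $k_x\ge1$, and $m=\sum_xk_x$. The set of files is $\mathcal F$, with $|\mathcal F|\le m$. A *configuration* gives each file $f$ a non-empty set $S_f\subseteq X$ of holders, with at most $k_x$ files at each $x$.

For non-empty $A,B\subseteq X$, let $L(A,B)$ be the least total length of a set of edges (pairs of processors) that connects each point of $B$ to some point of $A$. The costs are as follows.

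- A read of $f$ at $x$ costs $L(S_f,\{x\})$.
- A write to $f$ at $x$ costs $L(\{x\},S_f)$.
- Before each request, the configuration may be changed from $S$ to $S'$ at cost $D\sum_fL(S_f,S_f')$. Such a change is one step, so full caches can exchange files.

The initial configuration is given, and the adversary is oblivious. As usual, competitiveness allows an additive term independent of the request sequence. We write $\lesssim$ for an inequality that holds up to such a term and an absolute constant factor. Logarithms are to base 2.

**HSTs.** Until §6 the processors are the leaves of a rooted tree $T$, all at level $0$. A node $v$ at level $i$ has weight $w_v=10^i$, which is the length of its parent edge if it has one. Let $T_v$ be its subtree, and let $K_v$ be the total capacity of $T_v$. We use $c$ for a child of a node $u$.

For a sequence of numbers, let $\operatorname{var}(a)=\sum_t|\Delta a^t|$, where $|\Delta a^t|=|a^t-a^{t-1}|$. For a sequence of sets, $|\Delta a^t|$ is the size of the symmetric difference.

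**The basic problem.** We first solve a read-only version. At time $t$ the algorithm sees $(f_t,x_t)$ and must move to a configuration in which $x_t$ holds $f_t$. If $Y_v^t$ is the set of files stored in $T_v$, the cost is $\sum_vw_v\operatorname{var}(Y_v)$. Deletions from $Y_v$ exceed insertions by at most $m$, so up to $\lesssim$ we may count only insertions. The *request path* consists of $x_t$ and its ancestors.

### 2.1 The Relaxation

Fix a file $f$ and an internal node $u$. At any time one child of $u$ is *preferred* for $f$, and each other child owns one *token* for $f$. These tokens belong to $u$ and have weight $w_u/10$. Initially we prefer a child whose subtree holds $f$, if there is one, and otherwise an arbitrary child.

Suppose $f$ is requested below a child $c$ that is not preferred. Then the token of $c$ is *called*. It is handed to the preferred child, and $c$ becomes preferred. These rules depend only on the requests and the initial configuration.

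At each time, a solution to the relaxation chooses:

- a set $P_v\subseteq\mathcal F$ for each node $v$, with $P_{\rm root}=\mathcal F$;
- an integer *quota* $Q_v\ge0$ for each node $v$;
- a bit $Q_e$ for each token $e$, which is $1$ if $e$ is *held*.

Think of $P_v$ as the distinct files kept in $T_v$, and of $Q_v$ as the rest of its memory. The constraints are

$$f_t\in P_v\quad\text{for every $v$ on the request path},\tag{R1}$$

$$Q_u\ge\sum_{c}Q_c+\sum_{\text{tokens $e$ of $u$}}Q_e\quad\text{for every internal }u,\tag{R2}$$

$$|P_v|+Q_v\le K_v\quad\text{for every }v.\tag{R3}$$

Let $\operatorname{miss}(e)$ count the times $t$ at which $e$ is called and $Q_e^t=0$. The cost of the solution is

$$\sum_vw_v\big(\operatorname{var}(P_v)+\operatorname{var}(Q_v)\big)+\sum_ew_e\big(\operatorname{var}(Q_e)+\operatorname{miss}(e)\big).$$

Initially $P_v=Y_v^0$ and $Q_v=K_v-|Y_v^0|$, and the token of $c$ for $f$ is held exactly when $f\in Y_c^0$.

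**Claim 2.1 (Validity).** *Every solution to the basic problem yields a solution to the relaxation of at most $8$ times its cost.*

*Proof.* Set $P_v=Y_v$ and $Q_v=K_v-|Y_v|$. Then (R1) and (R3) hold, and these variables cost at most twice the basic cost.

Fix $f$ and $u$. Let $C^t$ be the set of children $c$ with $f\in Y_c^t$. Let $I^t$ be the set of tokens for $f$ that they own after the handover at time $t$. We hold a subset of $I^t$ of size $\max(|C^t|-1,0)$, changing it as little as possible. Summed over $f$, these sizes equal $\sum_c|Y_c|-|Y_u|=Q_u-\sum_cQ_c$. This gives (R2).

Say that a call at time $t$ is *bad* if the previously preferred child $c'$ is not in $C^t$. The newly preferred child is in $C^t$, so after a call all of $I^t$ is held. Hence only bad calls are missed.

Let $s$ be the time at which $c'$ became preferred. Either $c'\in C^s$, or $s=0$ and $C^0=\emptyset$. In both cases, a bad call implies that $C$ changed during $(s,t]$. These intervals are disjoint, so there are at most $\operatorname{var}(C)$ bad calls.

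A handover changes $I$ only if the call is bad, so $\operatorname{var}(I)\le2\operatorname{var}(C)$. To update the held set, drop the tokens that left $I$ and then correct the size. This takes at most $2|\Delta I|+|\Delta C|$ changes. Changes and misses therefore total at most $6\operatorname{var}(C)$. Finally, the sum of $\operatorname{var}(C)$ over all files is $\sum_c\operatorname{var}(Y_c)$. ∎

### 2.2 The Truncated Hitting Set Constraints

We explain the connection with [GKP21]; the proofs do not depend on it. Let $T^+$ be $T$ with each token attached as a leaf to its node, and let $y(u,t)=(Q_u^{t-1}-Q_u^t)_+$ be the mass leaving $u$ at time $t$.

Fix a node $v$ and a set $A$ of tokens below it, each with a time $\tau_e$ at which it is held. Let $T_v^A$ be the subtree spanning $v$ and $A$. Give each of its nodes $u$ the latest time $\tau_u$ occurring below it. Apply (R2) at $u$ at time $\tau_u$, from the bottom up, and then apply (R3) at $v$. This gives

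$$\sum_{u\in T_v^A,\ u\ne v}\ \ \sum_{\tau_u<t\le\tau_{\operatorname{parent}(u)}}y(u,t)\ \ge\ |A|-\big(K_v-|P_v^{\tau_v}|\big).$$

At the root, this is the hitting set constraint of [GKP21] for $m-|\mathcal F|$ servers. At other nodes it is their truncated constraint, with the available memory in place of the online algorithm's server mass.

## 3 Composing the Local Solutions

The relaxation imposes no relation between the sets $P_v$ at different nodes. We show that it nevertheless loses only a constant factor.

**Lemma 3.1 (Placement).** *A solution to the relaxation can be converted online into a solution to the basic problem whose cost is $\lesssim$ its own.*

At each time we choose, from the top down, a set $Z_v$ of files that $T_v$ must store. Processor $x$ then stores exactly $Z_x$. We start with $Z_v^0=Y_v^0$ and maintain three invariants.

> **(I1)** $Z_{\rm root}=\mathcal F$, and $Z_u\subseteq\bigcup_cZ_c$ for each internal $u$.
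>
> **(I2)** $|Z_v|\le K_v-Q_v$ for each $v$.
>
> **(I3)** $f_t\in Z_v^t$ for each $v$ on the request path, and $Z_c^t\setminus Z_c^{t-1}\subseteq Z_u^t$ for each child $c$ of $u$.

Fix $u$, and suppose that $Z_u^t$ has been chosen. A pair $(f,c)$ is *eligible* if $f\in P_c$ and, after the handover at time $t$, one of the following holds:

- $c$ is preferred for $f$, and $f\in Z_u$; or
- the token of $c$ for $f$ is held.

Some eligible pairs are *pinned*. At time $0$ the eligible pairs are those with $f\in Y_c^0$, and all of them are pinned. A file of $Z_u$ with no pin is *loose*.

**Algorithm 1: Place$(u)$**

1. Unpin all pairs that are no longer eligible. If a child $c$ is on the request path, pin $(f_t,c)$.
2. Every file that was loose and still is loose stays with its child.
3. While a child $c$ has more than $K_c-Q_c$ pinned and loose files, take a loose file away from it.
4. Assign each unassigned loose file to a child that has room within this bound.
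5. Let $Z_c$ be the set of files pinned at $c$ or assigned to $c$.

*Proof of Lemma 3.1.* The pair pinned in step 1 is eligible, by (R1) and by (I3) at $u$. A child $c$ has at most $|P_c|\le K_c-Q_c$ pins, so step 3 succeeds.

Charge each loose file, and each pin at a preferred child, to its file in $Z_u$. No file is charged twice. Every other pin has its own held token. By (I2) at $u$ and (R2), the number of pins and loose files is at most

$$|Z_u|+\sum_eQ_e\le K_u-Q_u+\sum_eQ_e\le\sum_c(K_c-Q_c).$$

So step 4 succeeds, and the invariants hold for the children. At the root, (I2) is (R3). The invariants imply that the resulting configuration is legal and serves the request.

We now bound the cost. Let $\mathcal E$ and $\Pi$ be the sets of eligible and pinned pairs at $u$. A pair is pinned at most once during each period of eligibility, so $\operatorname{var}(\Pi)\le\operatorname{var}(\mathcal E)$.

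To follow $\mathcal E$ through one step, first update $Z_u$, the sets $P_c$ and the held tokens. Each single change affects at most one pair. Then perform the handover, if there is one; note that $f_t\in Z_u$ in that case. If the called token is held, the handover does not change $\mathcal E$. Otherwise it changes at most two pairs. Hence

$$\operatorname{var}(\Pi)\le\operatorname{var}(Z_u)+\sum_c\operatorname{var}(P_c)+\sum_e\big(\operatorname{var}(Q_e)+2\operatorname{miss}(e)\big).$$

In one step, the set of loose files changes by at most $|\Delta Z_u|+|\Delta\Pi|$. Step 3 displaces at most $|\Delta\Pi|+\sum_c|\Delta Q_c|$ files. Therefore

$$\sum_c|\Delta Z_c|\le|\Delta Z_u|+4|\Delta\Pi|+2\sum_c|\Delta Q_c|.$$

Combine the two bounds, multiply by $w_u/10$, and sum over $u$. With $\Gamma$ denoting the cost in the relaxation, we get

$$\sum_vw_v\operatorname{var}(Z_v)\le\tfrac12\sum_vw_v\operatorname{var}(Z_v)+8\Gamma.$$

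So the left side is at most $16\Gamma$.

Finally, suppose that $f$ enters $Y_v$ at time $t$. By (I1), no node of $T_v$ had $f$ in its $Z$-set at time $t-1$. Some leaf of $T_v$ has it now, and applying (I3) upwards shows that $f$ enters $Z_v$. So insertions into $Y_v$ are insertions into $Z_v$. ∎

## 4 Algorithm for the Relaxation

We solve the relaxation by tracking an optimum that is hidden from us. Consider any rooted tree with at most $M\ge2$ leaves, in which each child has one tenth of its parent's weight. A *quota vector* assigns non-negative numbers to its nodes so that $N_u\ge\sum_cN_c$.

Let $N^0,N^1,\dots$ be a finite sequence of random integer quota vectors on a finite probability space, with $N^0$ deterministic. We do not see them. We see only a filtration, trivial at time $0$, and write $\Pr_t$ and $\mathbb E_t$ for conditioning on what is known at time $t$. Let $\mu_u=\mathbb E\operatorname{var}(N_u)$.

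**Theorem 4.1 (Tracking Below the Median).** *Using an independent random seed, one can choose integer quota vectors $Q^t$ online, with $Q^0=N^0$, so that:*

*(a) for every node, time and seed, $\Pr_t[N_u^t\ge Q_u^t]>1/2$;*

*(b) if $N_u$ takes values in $\{0,1\}$, then $\Pr_{\rm seed}[Q_u^t=0]\le7\Pr_t[N_u^t=0]$;*

*(c) $\sum_uw_u\,\mathbb E\operatorname{var}(Q_u)\le O(\log M)\sum_uw_u\mu_u$.*

We describe a fractional algorithm here, and analyze and round it in §5.

### 4.1 Local Constraints and Their Composition

For $p\in[0,1]$, put $z=(2p-1)_+$ and

$$\rho(p)=3z^2-2z^3,\qquad\sigma(p)=z^2(1-z).$$

As functions of $p$, both are continuously differentiable. The derivative $\rho'$ is $24$-Lipschitz, and $\sigma'$ is $16$-Lipschitz. Also $|\sigma'|\le2$ and $0\le\rho'=12z(1-z)\le12\sqrt\sigma$.

At time $t$, let $p_{u,j}=\Pr_t[N_u^t\ge j]$ for $j\ge1$, and define

$$R_u=\sum_j\rho(p_{u,j}),\qquad V_u=\sum_j\sigma(p_{u,j}).$$

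Here $R_u$ is a cautious estimate of $N_u$, and $V_u$ measures its uncertainty. For $a\in[2,3]$, the function

$$g_a=\rho-a\sigma=(3-a)z^2+(a-2)z^3$$

is convex in $p$ and at least $z^3$. The local constraint at $u$ will be $q_u\ge R_u-aV_u$, for a suitable $a$. Such constraints compose.

**Lemma 4.2 (Composition Rule).** *For $a\in[2,3]$ and internal $u$, we have $\sum_c(R_c-aV_c)\le R_u-aV_u$.*

*Proof.* We have $g_a(p)=\int_0^1(p-\beta)_+\,g_a''(\beta)\,d\beta$ with $g_a''\ge0$. So it suffices to prove the inequality with $(p-\beta)_+$ in place of $g_a(p)$. Since $p_{u,j}$ is non-increasing in $j$,

$$\sum_j(p_{u,j}-\beta)_+=\max_{r\in\mathbb Z_{\ge0}}\big(\mathbb E_t\min(N_u^t,r)-\beta r\big).$$

Let $r_c$ attain this maximum for child $c$, and take $r=\sum_cr_c$. The claim follows from $\min(N_u,r)\ge\sum_c\min(N_c,r_c)$. ∎

### 4.2 The Main Procedure

Let $M_u$ be the number of leaves below $u$, and set

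$$\varepsilon=\frac1{40\log M},\qquad a_u=3-\frac{\log M_u}{\log M}\in[2,3].$$

The growth of $a_u$ down the tree supplies the slack that lets us move lazily.

For each $(u,j)$ we keep an estimate $\hat p_{u,j}$, initially equal to $p_{u,j}$. Whenever $|\rho(\hat p_{u,j})-\rho(p_{u,j})|>\varepsilon\sigma(p_{u,j})$, we reset it to $p_{u,j}$. Put $\hat R_u=\sum_j\rho(\hat p_{u,j})$. If $p_{u,j}\le1/2$, the rule forces $\rho(\hat p_{u,j})=0$. Hence

$$|\hat R_u-R_u|\le\varepsilon V_u,\qquad\hat R_u\le\operatorname{med}_u:=|\{j:p_{u,j}>1/2\}|.\tag{1}$$

At each time we update these estimates, set $q_{\rm root}=\hat R_{\rm root}$, and call the procedure Split on the internal nodes from the top down. The goal is the following invariant.

> **(I4)** $R_u-a_uV_u\le q_u\le\hat R_u$ for every node $u$.

### 4.3 The Local Update Procedure

Fix $u$, and let $\nu_c=M_c/M_u$. One child $h$ with the largest $\nu_c$ is *heavy*, and the others are *light*. For a light child put

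$$\varepsilon_c=\varepsilon\log(1/\nu_c),\qquad\delta_c=\nu_c^2.$$

Since $\nu_c\le1/2$, we have $\varepsilon\le\varepsilon_c\le1/40$ and $\varepsilon_c\delta_c\le\varepsilon\nu_c$. Each light child keeps a number $\theta_c$, initially $0$, which estimates its share of the uncertainty.

**Algorithm 2: Split$(u)$**

1. Let $W=\sum_cV_c$ and $G=\big(\sum_c\hat R_c-q_u\big)_+$. If $W>0$, let $\pi_c=V_c/W$.
2. For each light $c$: if $W>0$ and $|\theta_c-\pi_c|>\varepsilon_c(\pi_c+\delta_c)$, reset $\theta_c\gets\pi_c$.
3. For each light $c$: set $\eta_c=(1+8\varepsilon_c)(\theta_c-\varepsilon_c\delta_c)_+$ and $q_c=\hat R_c-\eta_cG$.
4. Set $q_h=\min\big\{\hat R_h,\ q_u-\sum_{c\text{ light}}q_c\big\}$.

Thus each light child absorbs roughly its share of the shortage $G$, and the heavy child gets what remains. We always have $\theta_c\in[0,1]$. Step 2 keeps $\sum_c\theta_c\le3/2$, so $\sum_c\eta_c\le2$.

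## 5 Analysis Details

We need three lemmas, proved in §5.1, §5.2 and §5.3.

**Lemma 5.1 (Feasibility).** *Invariant (I4) holds at all times. Moreover, $q$ is a quota vector and $q^0=N^0$.*

**Lemma 5.2 (Movement).** $\sum_uw_u\,\mathbb E\operatorname{var}(q_u)\le O(1/\varepsilon)\sum_uw_u\mu_u$.

**Lemma 5.3 (Rounding).** *Let $q^t$ be quota vectors with entries in $\frac1\Lambda\mathbb Z$, and let $q^0$ be integral. Given a uniform seed in $\{1,\dots,\Lambda\}$, one can choose integer quota vectors $Q^t$ online so that $Q_u^t\in\{\lfloor q_u^t\rfloor,\lceil q_u^t\rceil\}$ has mean $q_u^t$, and*

$$\sum_uw_u\,\mathbb E_{\rm seed}\operatorname{var}(Q_u)\le O(1)\sum_uw_u\operatorname{var}(q_u).$$

*Proof of Theorem 4.1.* By (I4) and (1), $q_u\le\operatorname{med}_u$. If $N_u\in\{0,1\}$, then also $1\ge q_u\ge z^3\ge1-6(1-p_{u,1})$.

Replace $q$ by $\lfloor\Lambda q\rfloor/\Lambda$, which is again a quota vector and leaves integer entries unchanged. There are finitely many outcomes and times. So for large $\Lambda$, this at most doubles each $|\Delta q_u|$, and it multiplies each positive value of $1-q_u$ by at most $7/6$. Now apply Lemma 5.3. Parts (b) and (c) follow. Part (a) holds because $\operatorname{med}_u$ is an integer, so that $Q_u\le\operatorname{med}_u$. ∎

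**Theorem 5.4 (Competitiveness for the Basic Problem).** *The basic problem on an HST has an $O(\log m)$-competitive randomized algorithm.*

*Proof.* First fix a horizon and a distribution over request sequences of that length. For each sequence, apply Claim 2.1 to an optimal basic solution, and call the result $(P^*,Q^*)$. We observe only the requests made so far. Apply Theorem 4.1 separately to the following trees.

- The tree $T^+$, with hidden vector $Q^*$. It has at most $n+(n-1)m\le m^2$ leaves. The output gives the quotas and the held tokens.
- For each non-root $v$, a star with one leaf of weight $w_v$ for each file. The hidden value of leaf $f$ is $\mathbf 1[f\in P_v^*]$, and that of the center is $|P_v^*|$. The leaves with output $1$ form $P_v$.

By (a), every leaf with hidden values in $\{0,1\}$ has output in $\{0,1\}$. Constraint (R1) follows from (b), and (R2) holds because the output is a quota vector.

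For (R3), fix the seeds and the requests so far. By (a), each of the events $Q_v^*\ge Q_v$ and $|P_v^*|\ge|P_v|$ has conditional probability more than $1/2$. (At the root, the second event is certain.) Some outcome lies in both, and there

$$|P_v|+Q_v\le|P_v^*|+Q_v^*\le K_v.$$

Whether a token is called at time $t$ is known at time $t$. So by (b), we expect at most $7$ times as many misses of each token as the hidden solution. With (c) and Claim 2.1, our expected cost in the relaxation is at most $\alpha\,\mathbb E[\mathrm{OPT}]$. Here $\alpha=O(\log m)$, and OPT is the basic optimum. On prefixes of probability zero we continue in any feasible way.

There are finitely many requests and feasible states. Apply the minimax theorem to the payoff $\text{cost}-\alpha\,\mathrm{OPT}$. It gives one randomized algorithm with expected cost at most $\alpha\,\mathrm{OPT}$ on every sequence of the given length. The bound extends to shorter sequences, since repeating the last request does not increase OPT.

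To remove the horizon, describe an algorithm by the probability it gives to each finite state sequence on each finite request sequence. These are countably many numbers in $[0,1]$. Each consistency condition and each cost bound is a closed condition on finitely many of them. A diagonal subsequence, taken as the horizon grows, therefore converges to an algorithm that works for all finite sequences. Lemma 3.1 completes the proof. ∎

### 5.1 Proving the Invariant

*Proof of Lemma 5.1.* At the root, (I4) follows from (1). Assume it at $u$, and put $a=a_u$ and $F_c=R_c-aV_c$. The upper bounds $q_c\le\hat R_c$ are immediate. By Lemma 4.2, $s:=q_u-\sum_cF_c\ge0$. By (1),

$$(a-\varepsilon)V_c\le\hat R_c-F_c\le(a+\varepsilon)V_c.$$

Summing over $c$ gives

$$G\le(a+\varepsilon)W,\qquad G+s\ge(a-\varepsilon)W.\tag{2}$$

If $W=0$, then $G=0$ and every child receives $\hat R_c=R_c$. So assume $W>0$.

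*Light children.* Step 2 ensures $\eta_c\le(1+8\varepsilon_c)(1+\varepsilon_c)\pi_c\le(1+10\varepsilon_c)\pi_c$. By (1) and (2),

$$R_c-q_c\le\big(\varepsilon+(1+10\varepsilon_c)(a+\varepsilon)\big)V_c\le(a+40\varepsilon_c)V_c=a_cV_c.$$

*The heavy child.* Let $\eta$, $\pi$ and $\nu$ be the sums of $\eta_c$, $\pi_c$ and $\nu_c$ over the light children. Let $r=q_u-\sum_{c\text{ light}}q_c$. Since $\hat R_h\ge R_h-a_hV_h$, it suffices to prove the same lower bound for $r$.

If $\eta\ge1$, then $r\ge\hat R_h$ by the definition of $G$. Suppose $\eta<1$. By (2), $s+\eta G\ge\eta(a-\varepsilon)W$, so

$$r=F_h+s+\eta G-\sum_{c\text{ light}}(\hat R_c-F_c)\ \ge\ F_h+\big(\eta(a-\varepsilon)-\pi(a+\varepsilon)\big)W.$$

Step 2 also ensures

$$\eta_c\ge(1+8\varepsilon_c)\big((1-\varepsilon_c)\pi_c-2\varepsilon_c\delta_c\big)\ge(1+6\varepsilon)\pi_c-4\varepsilon\nu_c.$$

Summing and using $\nu\le1$, we get $\eta\ge(1+2\varepsilon)\pi-4\varepsilon\nu(1-\pi)$. Now $(1+2\varepsilon)(a-\varepsilon)\ge a+\varepsilon$ and $(1-\pi)W=V_h$. Hence $r\ge F_h-12\varepsilon\nu V_h$. This suffices, because

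$$a_h-a=40\varepsilon\log\frac1{1-\nu}\ge12\varepsilon\nu.$$

So (I4) holds everywhere, and it implies $q\ge0$. Step 4 gives $\sum_cq_c\le q_u$. At time $0$ all $V_u$ vanish, so (I4) gives $q^0=N^0$. ∎

### 5.2 Bounding the Movement

We first bound the fluctuations of one posterior probability.

**Claim 5.5.** *Let $B^t$ be random bits with $B^0$ deterministic, and let $p^t=\mathbb E_tB^t$. Suppose $\hat p^0=p^0$, and each $\hat p^t\in\{\hat p^{t-1},p^t\}$ is chosen online. Then $\mathbb E\sum_t|\Delta\hat p^t|^2\le\mathbb E\operatorname{var}(B)$.*

*Proof.* Use the potential $(B-\hat p)^2$, which starts at $0$ and is non-negative. Changing $B$ raises it by at most $|\Delta B|$. Changing $\hat p$ afterwards lowers its conditional expectation at time $t$ by

$$(p^t-\hat p^{t-1})^2-(p^t-\hat p^t)^2=|\Delta\hat p^t|^2.\qquad∎$$

We apply this to the bits $B_{u,j}=\mathbf 1[N_u\ge j]$, for which $\sum_j\mathbb E\operatorname{var}(B_{u,j})=\mu_u$.

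**Claim 5.6.** *For each node $u$:*

*(i) $\mathbb E\operatorname{var}(\hat R_u)\le168\mu_u/\varepsilon$;*

*(ii) $\mathbb E\sum_t\big|\mathbb E_{t-1}[V_u^t-V_u^{t-1}]\big|\le10\mu_u$.*

*Proof.* (i) Consider a reset from $\hat p$ to $p$. Put $b=|\hat p-p|$ and $\xi=|\rho(\hat p)-\rho(p)|>\varepsilon\sigma(p)$. By Taylor's theorem and the AM-GM inequality,

$$\xi\le12\sqrt{\sigma(p)}\,b+12b^2\le\frac{\varepsilon\sigma(p)}2+\frac{84b^2}\varepsilon.$$

Thus $\xi\le168b^2/\varepsilon$, and Claim 5.5 applies.

(ii) For one bit, $\sigma(p^t)-\sigma(p^{t-1})$ is within $8|\Delta p^t|^2$ of $\sigma'(p^{t-1})(p^t-p^{t-1})$. Also $\mathbb E_{t-1}[p^t-p^{t-1}]=\mathbb E_{t-1}[B^t-B^{t-1}]$. The linear terms contribute at most $2\mu_u$. The quadratic terms contribute at most $8\mu_u$, by Claim 5.5 with $\hat p=p$. ∎

**Claim 5.7.** *At each internal node, $\mathbb E\sum_tW^t\sum_{c\text{ light}}|\Delta\theta_c^t|\le O(1/\varepsilon)\sum_c\mu_c$.*

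*Proof.* Consider the potential

$$\Psi=\sum_{c\text{ light}}\frac1{\varepsilon_c}\Big((V_c+\delta_cW)\ln\frac{1+\delta_c}{\theta_c+\delta_c}+W\theta_c\Big).$$

It is non-negative and starts at $0$. Each logarithm in it lies between $0$ and $3\log(1/\nu_c)=3\varepsilon_c/\varepsilon$. So for fixed $\theta$, the potential is linear in the values $V_c$ of all the children, with non-negative coefficients at most

$$\frac1\varepsilon\Big(3+3\sum_c\delta_c+\sum_c\theta_c\Big)\le\frac8\varepsilon.$$

In step $t$, first update the values $V_c$. The coefficients were known at time $t-1$. By Claim 5.6(ii), the expected increase over all steps is at most $(80/\varepsilon)\sum_c\mu_c$.

Next perform the resets. For a reset of $\theta_c$, put $x=\pi_c+\delta_c$ and $y=\theta_c+\delta_c$, using the old value of $\theta_c$. Since $|x-y|>\varepsilon_cx$, we have $|x-y|\ge\frac{\varepsilon_c}2\max(x,y)$. The reset lowers $\Psi$ by

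$$\frac W{\varepsilon_c}\Big(x\ln\frac xy+y-x\Big)\ge\frac W{\varepsilon_c}\cdot\frac{(x-y)^2}{2\max(x,y)}\ge\frac W4|\Delta\theta_c|.\qquad∎$$

*Proof of Lemma 5.2.* Fix an internal node $u$. For a light child,

$$|\Delta q_c|\le|\Delta\hat R_c|+\eta_c^{t-1}|\Delta G|+G^t|\Delta\eta_c|.$$

Here $\sum_c\eta_c\le2$ and $|\Delta\eta_c|\le2|\Delta\theta_c|$. Also $G\le4W$ by (2), and $|\Delta G|\le|\Delta q_u|+\sum_c|\Delta\hat R_c|$. For the heavy child,

$$|\Delta q_h|\le|\Delta\hat R_h|+|\Delta q_u|+\sum_{c\text{ light}}|\Delta q_c|.$$

Claims 5.6(i) and 5.7 now give

$$\sum_c\mathbb E\operatorname{var}(q_c)\le5\,\mathbb E\operatorname{var}(q_u)+O(1/\varepsilon)\sum_c\mu_c.$$

Multiply by $w_u/10$, sum over $u$, and add Claim 5.6(i) for the root. The terms with factor $5$ make up at most half of the left side, and the lemma follows. ∎

### 5.3 Rounding

*Proof of Lemma 5.3.* View $Q_u$ as an integer vector with one entry per seed, and let $\|\cdot\|$ be the average absolute entry. We keep each $Q_u$ *balanced*, meaning that its entries differ by at most $1$, with mean $q_u$. Its entries then lie in $\{\lfloor q_u\rfloor,\lceil q_u\rceil\}$.

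The mean of a balanced vector can be changed by $\Delta q$ at cost $|\Delta q|$, by repeatedly raising a smallest entry or lowering a largest one. Update the root in this way, and proceed downwards.

Give each internal node $u$ a dummy child with value $q_u-\sum_cq_c\ge0$. We maintain that the vectors of all its children sum to $Q_u$. Once $Q_u$ is updated, correct the mean of each child. This costs at most $b:=|\Delta q_u|+2\sum_c|\Delta q_c|$, where the sum is over the real children.

The residual $r=Q_u-\sum Q_c$, with the dummy included, now has mean zero and $\|r\|\le\|\Delta Q_u\|+b$. While $r\ne0$, choose seeds with $r(\omega)>0>r(\omega')$. Since $Q_u$ is balanced,

$$\sum Q_c(\omega)\le Q_u(\omega)-1\le Q_u(\omega')<\sum Q_c(\omega').$$

So some child has $Q_c(\omega')=Q_c(\omega)+1$. Swap these two entries. The swap preserves balance and the mean, and it reduces $\|r\|$ by exactly its cost. Altogether,

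$$\sum_c\|\Delta Q_c\|\le\|\Delta Q_u\|+2b\le3\|\Delta Q_u\|+4\sum_c|\Delta q_c|.$$

Multiply by $w_u/10$ and sum over nodes and times, as before. ∎

## 6 Extension to Reads and Writes

For a set $A$ of leaves, let $U(A)$ consist of these leaves and their ancestors. Let $L_T(A,B)$ be the total weight of $U(B)\setminus U(A)$. The *tree problem* is distributed paging with $L_T$ in place of $L$. Note that $L_T$ satisfies the triangle inequality. We use $d_T$ for distances in $T$.

**Claim 6.1.** *If $d\le d_T$, then $L\le3L_T$. If $T$ is random and $\mathbb E\,d_T\le\beta d$, then $\mathbb E\,L_T\le\beta L$.*

*Proof.* Add the points of $B\setminus A$ to $A$ one at a time. When adding $x$, let $u$ be its highest ancestor (possibly $x$ itself) with no current point below it. Some current point is within distance $3w_u$ of $x$. Each $u\in U(B)\setminus U(A)$ is used at most once, which proves the first part.

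For the second, take an optimal edge set for $L(A,B)$. For each $u\in U(B)\setminus U(A)$, one of its edges has exactly one end in $T_u$. So $L_T(A,B)$ is at most the $d_T$-length of this edge set. ∎

### 6.1 Writes

**Lemma 6.2.** *For $D=1$, the tree problem has an $O(\log m)$-competitive randomized algorithm.*

*Proof.* Let OPT be the optimum of the tree problem. Treat all requests as reads, and run the algorithm of Theorem 5.4 on them. We call its copies *virtual*.

*The basic optimum is $\lesssim\mathrm{OPT}$.* Suppose the optimum serves a request $(f,x)$ while $x\notin S_f$. Let $x'$ be the nearest holder of $f$, and let $b=L_T(S_f,\{x\})$. All leaves are at the same level, so $L_T(\{x\},\{x'\})=b$. In particular, a write costs at least as much as a read.

Move $f$ from $x'$ to $x$. If $x$ is full, move another file from $x$ to $x'$, discarding it if $x'$ already has it. Undo this after the request. The insertions cost at most $4b$. So the virtual algorithm has expected cost $\lesssim\log m\cdot\mathrm{OPT}$.

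*The real copies.* Fix a file $f$. Let $O$ be the set of nodes with a virtual copy of $f$ below them. We keep a set $A$ of *active* nodes, closed under taking ancestors and initially equal to $O$. After serving each request, we update the virtual copies and then do the following.

1. If the request is for $f$, add the request path to $A$. If it is a write to $f$, also delete all other nodes from $A$.
2. While some internal $u\in A\cap O$ has no child in $A\cap O$, *repair* $u$: add to $A$ a path from $u$ down to a virtual copy.

The real holders of $f$ are the leaves in $A\cap O$. They form a non-empty subset $S_f$ of the virtual holders, so the capacities are respected. Moreover, $U(S_f)=A\cap O$.

A read or a reconfiguration pays only for nodes that enter $A\cap O$ in that step. A write pays only for nodes that leave it. The weighted variation of $O$, summed over files, is the virtual cost. It remains to bound the weight added to $A$, since this also bounds the deletions.

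*Repairs.* No repair is needed right after a write to $f$. A node just added to $A$ needs no repair either. So a repaired node $u$ was active in the previous step. Some child of $u$ has just entered or left $O$, since otherwise $u$ would still have a child in $A\cap O$. The repair adds weight at most $10/9$ times that child's weight, which we charge to the virtual cost.

*Request paths.* Suppose a request at time $t$ adds $u$ to $A$. Unless this is the first addition of $u$, the node was last deleted by a write at some time $s<t$, made outside $T_u$. There are three cases.

- The optimum has $f$ in $T_u$ at time $s$, and pays $w_u$ for that write.
- The optimum brings $f$ into $T_u$ between times $s$ and $t$, and pays $w_u$ for this.
- The optimum lacks $f$ in $T_u$ at time $t$, and $w_u$ is part of the cost of a read at time $t$.

For fixed $f$ and $u$, the intervals $[s,t]$ are disjoint. A write costs at least as much as a read, so these charges total at most $2\,\mathrm{OPT}$. ∎

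### 6.2 The Final Analysis

**Lemma 6.3.** *For every $D\ge1$, the tree problem has an $O(\log m)$-competitive randomized algorithm.*

*Proof.* Pass each request, independently with probability $1/D$, to the algorithm of Lemma 6.2, and copy its configurations. The configuration that serves a request is independent of that request's coin. So our expected cost is $D$ times that algorithm's expected cost on the sample.

An offline solution for the sample can use the optimum's configuration at each sampled request. By the triangle inequality, its expected cost with unit file size is at most $\mathrm{OPT}/D$. ∎

*Proof of Theorems 1.1 and 1.3.* By [FRT04], after scaling, every $n$-point metric has a distribution over finitely many HSTs of our form with $d\le d_T$ and $\mathbb E\,d_T\le\beta d$, where $\beta=O(\log n)$. For an ultrametric, rounding distances up to powers of $10$ gives a single tree with $\beta=O(1)$.

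Sample $T$ and run the algorithm of Lemma 6.3. By Claim 6.1, our true cost is at most three times our tree cost. The expected tree optimum is at most $\beta$ times the true optimum. The competitive ratio is therefore $O(\beta\log m)$. ∎

## 7 The Lower Bound

Fix $J\ge1$ and $k\ge2$, and put $n_0=2^J$. The processors are the points $1,\dots,n_0$ of the line. A processor $x<n_0$ has *rank* $j$ if it is an odd multiple of $2^j$. Its capacity is then $(j+1)k$. Processor $n_0$ has capacity $Jk+1$. The total capacity is $(2n_0-2)k+1\le2n_0k$.

There are $Jk+1$ files, divided into *pools* $\mathcal P_0,\dots,\mathcal P_{J-1}$ of size $k$ and one *spare* file $f$. In the *standard configuration*, each processor of rank $j$ holds $\mathcal P_0\cup\dots\cup\mathcal P_j$, and processor $n_0$ holds every file. We start in this configuration.

### 7.1 The Request Sequence

A *phase* consists of rounds $j=0,\dots,J-1$. For round $j$, order $\mathcal P_j$ uniformly at random as $h_1,\dots,h_k$, and put $g_j=h_k$. The round has steps $i=0,\dots,k-1$. The *demands* of step $i$ are:

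- at each processor of rank $j'<j$, all files of $(\mathcal P_0\cup\dots\cup\mathcal P_{j'}\cup\{f\})\setminus\{g_{j'}\}$, which fill its cache;
- at each processor of rank $j$, all files of $\mathcal P_0\cup\dots\cup\mathcal P_{j-1}\cup\{f,h_1,\dots,h_i\}$.

The step consists of $\lceil Dn_0\rceil$ sweeps, each of which reads all the demands in a fixed order.

After the phase, replace each pool $\mathcal P_j$ by $(\mathcal P_j\setminus\{g_j\})\cup\{g_{j-1}\}$, where $g_{-1}=f$. The file $g_{J-1}$ becomes the spare. Phases use independent randomness.

**Claim 7.1.** *The optimum pays at most $Dn_0$ per phase.*

*Proof.* At the start of the phase, delete $g_j$ from every processor of rank $j$, for each $j$. Then copy $f$ along the line, starting at processor $n_0$. This costs $D(n_0-1)$ and satisfies every demand of the phase. The result is the standard configuration for the new pools. ∎

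### 7.2 The Online Cost

**Claim 7.2.** *In each round, every deterministic online algorithm pays at least $\frac{Dn_0}4\sum_{i=2}^k\frac1i$ in expectation.*

*Proof.* Fix round $j$, and let $C_i$ be the cost of step $i$. Call a step *settled* if one of its requests is served from a configuration containing all its demands. A sweep of cost zero makes no insertions, so all the demands were present at its first request. Any other sweep costs at least $1$. Hence an unsettled step costs at least $Dn_0$.

Fix $1\le i\le k-1$, and condition on the requests through step $i-1$. We show that

$$\mathbb E[C_{i-1}+C_i]\ge\frac{Dn_0}{2(k-i+1)}.\tag{3}$$

This is clear if step $i-1$ is unsettled. Otherwise, consider a configuration that settles it. Processors of rank below $j$ are filled by their demands. So files of $\mathcal P_j$ are stored only at multiples of $2^j$.

Each processor of rank $j$ has $jk+i$ demands. It therefore lacks at least one of the $k-i+1$ files $h_i,\dots,h_k$, and $h_i$ is uniform among these files. Let $b$ be the number of processors of rank $j$ that lack $h_i$. There are $n_0/2^{j+1}$ processors of this rank, so

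$$\mathbb E\,b\ge\frac{n_0}{2^{j+1}(k-i+1)}.$$

Suppose step $i$ is settled. Between the two settling configurations, the edges paid for copying $h_i$ connect each of these $b$ processors $x$ to another multiple of $2^j$. They therefore cover $[x-2^j,x]$ or $[x,x+2^j]$. For distinct $x$ of rank $j$, these intervals have disjoint interiors. Hence $C_{i-1}+C_i\ge D2^jb$.

If step $i$ is unsettled, the same bound holds, because $2^jb\le n_0$. This proves (3). Summing (3) over $i$ counts each step at most twice. ∎

*Proof of Theorem 1.2.* Use arbitrarily many phases. By Claims 7.1 and 7.2 and Yao's principle, the competitive ratio is at least $\frac J4\sum_{i=2}^k\frac1i$.

The theorem is trivial for $m<16$. Otherwise, let $n_0$ be the largest power of two that is at most $\min(n,\sqrt m/2)$, and let $k=\lfloor m/(2n_0)\rfloor\ge\lfloor\sqrt m\rfloor$. The total capacity is at most $m$. Since $n\le m$, we have $J=\Omega(\log n)$, and the sum is $\Omega(\log m)$. ∎

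Taking $J=1$ shows that Theorem 1.3 is optimal already for two processors.

## 8 Closing Remarks

The most immediate question is whether the ratio $O(\log n\log m)$ can be achieved in polynomial time. The reductions in §3 and §6 are efficient. It would therefore suffice to give an efficient $O(\log m)$-competitive algorithm for the relaxation of §2.

Our results do not determine the deterministic ratio, which Bartal, Fiat and Rabani [BFR95] conjectured to be $O(m)$ on every network. Claim 2.1 and Lemma 3.1 are deterministic, so they apply to that question on HSTs. General networks appear to need an argument that avoids a fixed tree embedding.
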